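\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\SI{\mathbb S}
\newcommand\eps{\epsilon}
\newcommand\rr{\mathbf r}
\newcommand\rs{\mathbf s}
\newcommand\rc{\mathbf c}

\begin{document}

\title{Closed affine $3$-manifolds need not be prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed orientable flat affine $3$-manifold with two connected summands $\SI^2\times\SI^1$. This answers Goldman's question on the primeness of closed affine $3$-manifolds in the negative. It follows that the toral $\pi$-submanifolds in Choi's decomposition theorem do occur. It also follows that a nontrivial connected sum of $3$-manifolds can carry a real projective structure, which answers a question of Cooper and Goldman.
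\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction and history}
An \emph{affine structure} on a $3$-manifold is an atlas with values in $\bR^3$ whose changes of charts are affine. If an affine map $g$ has all its eigenvalues of norm less than $1$ and fixes $q$, then $(\bR^3-\{q\})/\langle g\rangle$ is a \emph{Hopf manifold}. The image in it of a $g$-invariant closed half-space, with $q$ removed from its boundary, is a \emph{half-Hopf manifold}. Further examples of affine manifolds are in Sullivan and Thurston \cite{SuTh}.

Hopf manifolds are prime but not irreducible. Goldman asked whether every closed affine $3$-manifold is prime \cite[Open problems, Problem 6]{GTP}. Choi \cite{uaf} proved irreducibility for $2$-convex affine manifolds, and in particular for those with a parallel volume form. Wu \cite{Wu} treated spheres that develop onto convex spheres.

The strongest result so far is Choi's decomposition theorem \cite[Theorem 1.3]{Choi}. It cuts a closed affine $3$-manifold that is not Hopf into $2$-convex pieces, concave pieces with incompressible boundary, and certain radiant solid tori or solid Klein bottles called \emph{toral $\pi$-submanifolds}. If there is no toral $\pi$-submanifold, the manifold is prime \cite[Corollary 1.4]{Choi}. Whether toral $\pi$-submanifolds occur is left open there. Unconditional primeness had been announced in the earlier preprint \cite{ChoiPre}, but the later paper \cite{Choi} does not retain that claim.

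Affine structures are special real projective structures. Cooper and Goldman \cite{CG} proved that $\bR P^3\#\bR P^3$ has no real projective structure, and asked whether a connected sum can ever have one. See \cite{Coban,Choi22} for related nonexistence results.

\subsection{Main results}
We show that the hypothesis in Choi's criterion cannot be removed.

\begin{theorem}\label{thm:main}
There is a closed connected orientable affine $3$-manifold $M$ such that
\[ M\cong M_0\,\#\,(\SI^2\times\SI^1)\,\#\,(\SI^2\times\SI^1) \]
for some closed $3$-manifold $M_0$. In particular, $M$ is not prime.
\end{theorem}

\begin{corollary}\label{cor:many}
For every $k$, there is a closed orientable $3$-manifold with at least $k$ prime summands that admits an affine structure, and hence a real projective structure.
\end{corollary}

\begin{corollary}\label{cor:toral}
There are closed affine $3$-manifolds that are not Hopf and contain toral $\pi$-submanifolds.
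\end{corollary}

We do not identify $M_0$, and we do not decide which connected sums are affine.

\subsection{Outline}
In Section \ref{sec:prel}, we show that a closed geodesic whose holonomy expands along it and contracts across it can be replaced by a totally geodesic boundary torus. Such a torus can then be removed by doubling. In Section \ref{sec:saddle}, we give a closed geodesic of a flat torus this kind of holonomy, changing the structure only near three circles. In Section \ref{sec:sphere}, we build an open branched affine manifold with a nonseparating sphere that passes through four Hopf manifolds. In Section \ref{sec:close}, we close this manifold up, remove its singular lines, and prove the main results.

Several ideas have precedents. Compactifying orbits of diagonal groups by faces and gluing along them comes from Benoist's theory of bricks \cite{Ben}. Ballas, Danciger and Lee \cite{BDL} deform cusps to totally geodesic tori and double, in convex projective geometry. Slit constructions are standard for translation and dilation surfaces \cite{DFG}. The shape of our sphere was suggested by saddle surfaces with four horns, as in Martinez-Maure \cite{MM}. No results of these papers are used.

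\section{Preliminary}\label{sec:prel}

\subsection{Slits}
A \emph{branched affine manifold} is a $3$-manifold with an affine structure off a closed $1$-submanifold. Near this \emph{singular set}, the structure is pulled back from a ball by the double cover branched along a diameter.

Let $D,D'$ be two surfaces with geodesic boundary, called \emph{slits}, whose neighborhoods are identified affinely. To \emph{cross-glue} them is to cut along both and glue each side of $D$ to the opposite side of $D'$. Their boundary becomes singular.

Suppose that $D$ and $D'$ lie in sheets $\alpha$ and $\beta$, and that a band runs transversally through the interior of $D$. Draw the part of the band before $D$ in $\alpha$, and the part after it in $\beta$. After the cross-gluing, these two parts form one band, which can be cross-glued with a whole copy of the band lying elsewhere. We record this by $\alpha\xrightarrow{D}\beta$.

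This rule is local, so it can be applied at many places at once, even if bands pass through one another cyclically. The result is a branched affine manifold provided that, within each sheet, slits meet only where one ends on another as prescribed.

\subsection{Saddle ends}
Let $\Omega$ be the universal cover of $\bR^2-\{0\}$; it is a chain of quadrants. Let $\Gamma\cong\bZ^2$ act on $\bR\times\Omega$ by lifts of positive diagonal matrices. Suppose that $\Gamma$ contains
\begin{itemize}
\item a quadrant-preserving lift $\gamma$ of $\mathrm{diag}(\lambda,a,b)$ with $\lambda>1$ and $a,b<1$;
\item an element that shifts the quadrants.
\end{itemize}
Then $\Gamma$ acts on $\Omega$ freely, properly and cocompactly, so $((0,\infty)\times\Omega)/\Gamma\cong T^2\times\bR$. Consider the end reached by points $(w,v)$ with $v\to0$, while $\log w$ and the angle of $v$ stay bounded. An end of an affine manifold isomorphic to such an end is a \emph{saddle end}.

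For example, removing a closed geodesic with holonomy $\mathrm{diag}(\lambda,a,b)$ as above, the first axis being the geodesic, produces a saddle end. A finite cover of a saddle end is a saddle end.

\begin{lemma}\label{lem:double}
Let $X$ be an affine $3$-manifold with finitely many ends, all of them saddle ends. Then $X$ is the interior of a compact manifold whose double has an affine structure extending that of $X$.
\end{lemma}

\begin{proof}
The affine manifold $(\bR\times\Omega)/\Gamma$ is a line bundle over a torus. Take points $(w,v)$ going out the saddle end, and apply negative powers of $\gamma$ to bring $v$ into a compact set. Then $w\to0$. So the saddle end is the end of $\{w>0\}/\Gamma$ adjacent to the zero section, and we add the zero section to $X$. The map $w\mapsto-w$ is affine and commutes with $\Gamma$, so it glues two copies of the result affinely.
\end{proof}

\section{Turning closed geodesics into saddles}\label{sec:saddle}

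For $P>402$, let $T=\bR^3/P\bZ^3$. Let $H\subset T$ be the set of points with at least two coordinates in $[-201,201]$. It is a cube together with three square tubes around the coordinate circles.

\begin{proposition}\label{prop:device}
Let $201<y_0<P-201$. There are a link $L\subset H^o$, an affine structure on $T-L$, and a number $z_0$ with $|z_0|<201$, such that the following hold.
\begin{enumerate}
\item The structure is the standard one outside a compact subset of $H^o$.
\item All ends of $T-L$ are saddle ends.
\item The circle $\{y=y_0,\ z=z_0\}$ misses $L$ and is a closed geodesic. Its holonomy in the positive $x$-direction is
\[(x,y,z)\mapsto(\lambda x+b,\ y,\ z_0+\kappa(z-z_0)),\qquad \lambda>1>\kappa>0.\]
\end{enumerate}
\end{proposition}

The holonomy will be diagonal, so we can deform it one coordinate at a time.

\subsection{The link}
Put $n=200$, and call the integers in $[-n,n]$ \emph{heights}. Define two continuous odd functions $F$ and $G$.
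\begin{itemize}
\item $F$ is affine between consecutive odd integers and vanishes for $|x|\ge n-1$, and $F(2j+1)=(-1)^j$ for $1\le 2j+1\le n-3$.
\item $G$ is affine between consecutive even integers and vanishes for $|x|\ge n$, and $G(2j)=(-1)^{j+1}$ for $2\le 2j\le n-2$.
\end{itemize}
Let $\Phi_k$ be the affine function that agrees near $k$ with $F$ if $k$ is even, and with $G$ if $k$ is odd.

The eight heights $\pm1,\pm(n-2),\pm(n-1),\pm n$ are \emph{exceptional}, and the others are \emph{ordinary}. For ordinary $k$, we have $\Phi_k(k)=0$, and $\Phi_k$ has slope $\pm1$. For the first six exceptional heights, $|\Phi_k(k)|=1/2$ and the slope is nonzero. Finally $\Phi_{\pm n}=0$.

Let the \emph{sign} $\eta(k)$ be the sign of the slope of $\Phi_k$, with $\eta(\pm n)=+1$. Then $\eta(-k)=\eta(k)$, and $\eta(k+2)=-\eta(k)$ for $2\le k\le n-5$.

Choose twelve heights in $[10,n-10]$, called \emph{hubs}, at mutual distances at least $10$ and with the largest one, $o_*$, even. They are of two kinds.
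\begin{itemize}
\item There are four \emph{main} hubs, one for each parity and sign. Let $h(k)$ be the main hub with the sign of $k$ and the opposite parity.
\item For each exceptional $e$ there is a \emph{private} hub $o(e)$, with the sign of $e$ and the opposite parity.
\end{itemize}
Let $\Pi$ consist of the pairs $\{k,h(k)\}$ for $k$ ordinary and $\{e,o(e)\}$ for $e$ exceptional. Each pair contains a hub, and its two heights have a common sign.

To $\{s,t\}\in\Pi$, with $s$ odd and $t$ even, attach the three circles
\[ \{(y,z)=(s,t)\},\qquad \{(z,x)=(s,t)\},\qquad \{(x,y)=(s,t)\}. \]
We call them $x$-, $y$- and $z$-\emph{lines}. They are disjoint by parity. Their union $L$ is invariant under cyclic permutation of the coordinates.

Take a corner of the cube as base point. Let $t_x,t_y,t_z$ be the three straight loops through it, and let $\nu_x,\nu_y,\nu_z$ be the meridians of the tubes. The cube minus $L$ is a deformation retract of the complement of finitely many disjoint lines in $\bR^3$. That complement is a product of a punctured plane with $\bR$, so its group is free on meridians $\mu_\ell$. Attaching the tubes gives
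\begin{equation}\label{eq:pres}
\pi_1(H-L)=\langle\, t_x,t_y,t_z,\mu_\ell \mid [\mu_\ell,\lambda_\ell]=1\,\rangle,
\end{equation}
where $\lambda_\ell$ is a word representing the positively oriented parallel longitude of $\ell$.

\subsection{The action on the $x$-coordinate}
We denote an $x$-line by its pair $\pi\in\Pi$. We call the $y$- and $z$-lines \emph{horizontal}, and denote one by $(a,b)$, where $a$ is its $x$-coordinate and its \emph{column} $b$ is its other constant coordinate. The \emph{active} horizontal lines are
\begin{itemize}
\item[(1)] $(k,h(k))$ for $k$ ordinary;
\item[(2)] $(e,o(e))$ for $e$ exceptional;
\item[(3)] $(h(j),j)$ for $j=\pm o\pm1$, where $o$ is a hub.
\end{itemize}
We use a small parameter $m_{ab}$ for each active line, and put $m_{ab}=0$ for the other horizontal lines. We use a small parameter $\tau_\pi$ for each $x$-line, except that $\tau_\pi=0$ if the odd element of $\pi$ is less than $-o_*$.

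Define $\rho$ on the generators, with values in $\mathrm{Aff}^+(\bR)$, by
\begin{gather*}
\rho(t_x)(x)=x+P,\qquad \rho(t_y)=\rho(t_z)=\mathrm{id},\\
\rho(\mu_{ab})(x)=a+e^{m_{ab}}(x-a),\qquad \rho(\mu_\pi)=\rho(\lambda_\pi)^{\tau_\pi/P}.
\end{gather*}
The last formula is implicit. For $\tau=0$ its right side is the identity, so the implicit function theorem solves it smoothly. To first order, $\rho(\mu_\pi)$ is the translation by $\tau_\pi$. We impose the equations
\begin{itemize}
\item[(E1)] $\rho(\nu_y)=\rho(\nu_z)=\mathrm{id}$;
\item[(E2)] $\rho(\nu_x)(0)=0$;
\item[(E3)] $\rho(\lambda_{ab})(a)=a$ for every active line $(a,b)$.
\end{itemize}
By (E3), all relations in \eqref{eq:pres} hold. Modulo $\nu_y$ and $\nu_z$, the loop $\nu_x$ commutes with $t_x$. So (E1) makes $\rho(\nu_x)$ a translation, and (E2) makes it trivial. Hence, on $\pi_1(\partial H)$, the homomorphism $\rho$ is the $x$-part of the standard holonomy.

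Join a longitude to the parallel loop through the base point by an annulus made of two strips parallel to coordinate planes. Counting the lines that cross the annulus gives the three formulas below. Congruences are modulo $2$, and $\pi[b]$ is the element of $\pi$ that is not congruent to $b$.

To first order, $\rho(\lambda_{ab})$ is the vector field
\begin{equation}\label{eq:lin}
\sum_{a'<a,\ a'\not\equiv a} m_{a'b'}(x-a')+\Theta(b),\qquad \Theta(b)=\pm\sum_{\pi[b]<b}\tau_\pi .
\end{equation}
The logarithms of the multipliers of $\rho(\lambda_\pi)$ and $\rho(\lambda_{ab})$ are exactly
\begin{align}
w_\pi&=\sum_{k\in\pi}\ \pm\sum_{b'<k,\ b'\not\equiv k}m_{a'b'},\label{eq:w}\\
w_{ab}&=\sum_{a'<a,\ a'\not\equiv a} m_{a'b'}\ \pm\sum_{\pi[b]<b}\tau_\pi w_\pi/P.\label{eq:wab}
\end{align}
Here the horizontal meridians are oriented so that the first sum in \eqref{eq:lin} has a plus sign. The remaining signs depend only on the parity of $b$ or $k$.

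Let $j$ be within distance $2$ of $\pm o$ for a hub $o$, so that $h(j-1)=h(j+3)=:h$. A \emph{dipole at $j$} of strength $c$ adds $c$ to $\tau_{\{j-1,h\}}$ and $-c$ to $\tau_{\{j+3,h\}}$. It changes $\Theta(j)$ and $\Theta(j+2)$ by the same amount $\pm c$, and changes no other value of $\Theta$. Since $o_*$ is even and is the largest hub, none of the dipoles used below involves an odd height less than $-o_*$.

\begin{lemma}\label{lem:sub}
The equations {\rm(E1)--(E3)} have surjective differential at $(m,\tau)=0$.
\end{lemma}

\begin{proof}
The differential of (E2) is $\pm\sum\tau_\pi$, and one $\tau_\pi$ gives it any value.

Next use the lines of types (1) and (2), of which there is exactly one for each height $a$. Put $\tilde F(x)=\sum_{a\ \mathrm{odd}}m_{ab}\max(x-a,0)$. We can prescribe freely the values of $\tilde F$ at $-n+3,-n+5,\dots,n-3$, and the affine function it equals for large $x$. The latter is, up to sign, the differential of $\rho(\nu_z)$. The value of $\tilde F$ at an ordinary even height is the average of two consecutive free values, so all of these values can be prescribed too. The same holds with the parities exchanged. This handles (E1), and (E3) for type (1).

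The lines of types (2) and (3) lie in distinct columns. Going through these columns in increasing order, we correct each equation by a dipole at that column. Dipoles do not affect (E1), (E2), or the columns of the main hubs.
\end{proof}

\begin{lemma}\label{lem:curve}
There is a smooth curve $\eps\mapsto(m,\tau)$ of solutions, starting at $0$, with the following properties for small $\eps>0$.
\begin{itemize}
\item $w_{ab}$ has the sign of $a$, and $w_\pi$ has the sign opposite to that of the heights in $\pi$. Here signs of heights are meant in the sense of $\eta$.
\item As $\eps\to0$, the fixed point of $\rho(\lambda_{ab})$ tends to $a$, except for some inactive lines with $a$ a main hub, for which it tends to $a\pm1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sub}, any vector $(\dot m,\dot\tau)$ in the kernel of the differential is tangent to a curve of solutions. We build such a vector in three steps, using a large constant $K$.

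First, on the line of type (1) or (2) with $x$-coordinate $a$, let $\dot m$ be the jump at $a$ of $F'$ if $a$ is odd, and of $G'$ if $a$ is even. Then the first sum in \eqref{eq:lin} is $\Phi_a$. The linearization of (E1) holds because $F$ and $G$ have compact support.

Second, for each hub $o$, give the lines of type (3) in the columns $-o-1$, $-o+1$, $o-1$, $o+1$ the values $\pm K$, $\mp K$, $\pm K$, $\mp K$. Opposite columns have the same main hub, so these values cancel in \eqref{eq:lin} and in (E1). In \eqref{eq:w} they contribute only to the terms $k=\pm o$. Choose the sign so that the contribution is $-\eta(o)K$. Every pair contains a hub, so $\dot w_\pi$ has the required sign for large $K$.

Third, for $e\in\{\pm1,\pm(n-2),\pm(n-1)\}$, place a dipole at $o(e)$ making $\Theta(o(e))=-\Phi_e(e)$. For $e=\pm n$ and $o=o(e)$, place dipoles at $o$ and $o-2$ of strengths $c$ and $-c$, where $|c|=1/2$. Then $\Theta(o)=0$.

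Now \eqref{eq:lin} vanishes at $x=a$ for every active line, so our vector is in the kernel. For $a\ne\pm n$, the field \eqref{eq:lin} has slope of sign $\eta(a)$. Its zero is $a$, unless the line is $(h(b),b)$ with $b$ within distance $2$ of a private hub, in which case it may be $a\pm1/2$. This proves the assertions for $a\ne\pm n$.

The two remaining lines $(\pm n,o)$ are active, so their fixed point is exactly $a$. The first sum in \eqref{eq:wab} is empty or vanishes by (E1). Hence
\[ w_{ab}=\pm\frac{\eps^2}{P}\sum_{\pi[o]<o}\dot\tau_\pi\dot w_\pi+O(\eps^3). \]
The two lines of a dipole contain the same hub, and their other heights are not hubs or negatives of hubs. So a dipole with both lines in this sum contributes an amount bounded independently of $K$. Only the dipoles at $o$ and $o-2$ have exactly one line in the sum. These lines contain $o-1$ and $o-3$, which have opposite signs, so together they contribute $\pm2cK+O(1)$. A suitable sign of $c$ makes $w_{ab}>0$.
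\end{proof}

\subsection{Proof of Proposition \ref{prop:device}}
Let $\rho$ act on $x$ as in Lemma \ref{lem:curve}, and on $y$ and $z$ by cyclic symmetry. This gives representations $\rho_\eps$ of $\pi_1(H-L)$ by diagonal affine maps. They converge to the standard holonomy and agree with it on $\pi_1(\partial H)$. Move the lines of $L$ to the limiting positions of Lemma \ref{lem:curve}. The hubs are far apart, so this is an isotopy.

For each line, $\rho_\eps(\lambda)$ and $\rho_\eps(\mu)$ preserve an axis converging to the line, and they have a common fixed point on it. Moreover $\rho_\eps(\lambda)$ or its inverse expands the axis and contracts both transverse coordinates.

Take an $x$-line, say, and points $c_\eps$ on these axes converging to a point of the line. On the universal cover of a punctured tube around the line, put
\[ D_\eps(u,r,\theta)=\rho_\eps(\lambda)^{u/P}\rho_\eps(\mu)^{\theta/2\pi}\bigl(c_\eps+(0,r\cos\theta,r\sin\theta)\bigr). \]
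This map is equivariant, and it converges to the standard developing map in $C^1$ on compact sets.

Along the axis, $\rho_\eps(\mu)$ is the power $\rho_\eps(\lambda)^{\tau/P}$. Take $u+\tau\theta/2\pi$ as a new coordinate. The dependence on $(r,\theta)$ is then given by $r\,e^{\theta B}(\cos\theta,\sin\theta)$, where $B$ is a small diagonal matrix. This lifts to a diffeomorphism onto $\Omega$. So $D_\eps$ defines a saddle end.

We now apply the Ehresmann--Thurston argument \cite{CEG} to the compact complement in $H$ of thin tubes around $L$. Use the standard developing map near $\partial H$ and the maps $D_\eps$ near the tubes. In between, use any equivariant maps that converge in $C^1$ to the standard one. A partition of unity combines these into an equivariant map $C^1$-close to the standard developing map, hence an immersion for small $\eps$. This proves (1) and (2).

Consider the circle $\{y=y_0,\ z=-o_*\}$. Its holonomy is the translation by $(P,0,0)$ times conjugates of the meridians of the $y$-lines with $z<-o_*$. It acts as follows.
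\begin{itemize}
\item On $y$ it acts trivially, because the corresponding parameters $\tau_\pi$ are zero.
\item On $z$ it acts, to first order, by $\eps\Phi_{-o_*}$. So it has a fixed point $z_0$ near $-o_*$, and its logarithmic multiplier has sign $\eta(o_*)$.
\item On $x$ its logarithmic multiplier has sign $-\eta(o_*)$, by the second step in the proof of Lemma \ref{lem:curve}.
\end{itemize}
Thus the geodesic that enters $H$ along $\{y=y_0,\ z=z_0\}$ leaves along the same line, and stays $C^1$-close to it in between. A small diffeomorphism supported in $H^o-L$ makes the two coincide. Reflecting $x$ if necessary, we obtain (3). \qed

\section{A branched manifold with a nonseparating sphere}\label{sec:sphere}

\subsection{The tetrahedron}
Let $\Delta$ be the tetrahedron with vertices
\begin{gather*}
p_1=(0,0,0),\qquad p_2=(-100,0,-100),\\
p_3=(0,-100,100),\qquad p_4=(0,200,100).
\end{gather*}
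Let $\sigma$ be the affine map $p_1\mapsto p_3\mapsto p_2\mapsto p_4\mapsto p_1$. It permutes the four lines $p_1p_3$, $p_3p_2$, $p_2p_4$, $p_4p_1$.

Let $W_0$ be the double cover of $\bR^3$ branched along these lines. It consists of two sheets, $1$ and $2$. They are cross-glued along the faces $A=p_1p_3p_4$ and $A'=p_2p_3p_4$, and along the four plane sectors opposite to the angles of the quadrilateral $p_1p_3p_2p_4$. Let $\Delta_i$ be the copy of $\Delta$ in sheet $i$. The map $\sigma$ lifts to $W_0$ so as to preserve the two sheets outside $\Delta$ and exchange $\Delta_1$ with $\Delta_2$.

In this section, branch lines are allowed to cross at finitely many points. We separate them in Lemma \ref{lem:lattice}.

\subsection{The surgery at a vertex}
We describe the surgery at $p_1$. It is transported to the other vertices by $\sigma$, with new additional sheets for each vertex.

Let $\theta>0$ be small, let $a,\omega>0$ be much smaller, all three rational, and put $\delta=a\omega$. Define three \emph{ribbons}, each a double sector bounded by two lines:
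\begin{align*}
\rr&:\ x=0,\ y\text{ between }-z\text{ and }2z;\\
\rs&:\ z=1+x/4,\ |y|\le\omega|x+100|;\\
\rc&:\ z=3/2-x/4,\ |y|\le10|x-1-\omega|.
\end{align*}
Near $p_1$, the ribbon $\rr$ is the slit of $W_0$. Define the affine contraction
\[ g(x,y,z)=\bigl(a(x-24+8\delta)-\theta(z'+\delta),\ ay,\ z'\bigr),\qquad z'=(z-7)/2. \]
Its fixed point $q$ has $z=-7$. The images $g\rs$ and $g\rc$ lie in the planes
\[ x=(8a-\theta)(z+\delta)\quad\text{and}\quad x=-a(8z+46-8\delta)-\theta(z+\delta). \]
In the range that we use, they are very thin and within $O(\theta)$ of the $z$-axis.

We add five sheets. The sheet $U$ is the Hopf manifold $(\bR^3-\{q\})/\langle g\rangle$. The sheets $S,S'$ are those of the double cover $W_{\rs}$ of $\bR^3$ slit along $\rs$. The sheets $C,C'$ are those of the double cover $W_{\rc}$ slit along $\rc$.

A \emph{window} is an infinite strip parallel to the $y$-axis, lying over a segment of the $(x,z)$-plane. We cross-glue along the six windows below. The $e_j$ are very narrow and transverse to the ribbons indicated. An asterisk means that the copy in the second sheet is placed there by $g^{-1}$.
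\[
\begin{array}{c|l|l}
\text{window}&\text{position}&\text{sheets}\\ \hline
d& z=2,\ |x|\le1/2&1,\ C\\
d'& z=-1,\ |x|\le\theta/2&1,\ S^*\\
e_1&\text{across }\rs\text{ at }x=-99&1,\ S'\\
e_2&\text{across }g\rs\text{ at }z=103&2,\ S'^*\\
e_3&\text{across }\rc\text{ at }x=1+\omega/2&S,\ C'\\
e_4&\text{across }g\rc\text{ at }z=104&2,\ C'^*
\end{array}
\]
Each ribbon keeps one of its two slits, in the sheet $2$, $S$ or $C$ respectively. As $z$ increases, its other slit now follows this route:
\begin{align*}
\rr:&\quad 1\xrightarrow{d'}S\xrightarrow{g\rs}U\xrightarrow{\rc}C\xrightarrow{d}1,\\
\rs:&\quad S'\xrightarrow{e_1}1\xrightarrow{A'}2\xrightarrow{\rr}U\ \big|\ U\xrightarrow{\rc}C\xrightarrow{d}1\xrightarrow{A'}2\xrightarrow{e_2}S',\\
\rc:&\quad C'\xrightarrow{e_3}S\xrightarrow{\rs}U\ \big|\ U\xrightarrow{\rc}C\xrightarrow{d}1\xrightarrow{A'}2\xrightarrow{e_4}C'.
\end{align*}
At the bar we replace the ribbon by its $g$-image, which is the same surface in $U$. On its return to $S'$ or $C'$ it is in its original position. The piece of $\rr$ in $S$ is drawn at $g^{-1}\rr$. The passages through $A'$ only record the naming of the sheets of $W_0$.

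We call $W_0$ and the eight covers $W_{\rs},W_{\rc}$ \emph{worlds}. Every window joins two different worlds.

\begin{lemma}\label{lem:routes}
The routes are consistent, and in each sheet the slits meet only as prescribed. The windows of a world have disjoint projections to $\bR^3$, and these meet its branch lines only where a ribbon passes through.
\end{lemma}

\begin{proof}
The ribbons and windows at $p_1$ project to lines and segments of the $(x,z)$-plane. The passages of one ribbon through another are the following.
\begin{itemize}
\item $\rr$ passes through $g\rs$ at $z=-\delta$. There $|y|\le2\delta$ on $\rr$, while $g\rs$ has half-width more than $100\delta$.
\item $\rs$ passes through $\rr$ at $z=1$, where its half-width is $100\omega$.
\item $\rc$ passes through $\rs$ at $x=1$, where the half-widths are $10\omega$ and $101\omega$.
\item $\rr$, $g\rs$ and $g\rc$ pass through $\rc$ near $z=3/2$, where $\rc$ has half-width more than $10$.
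\end{itemize}
In each case, the wider ribbon joins at that place exactly the two sheets named in the route.

The slits of $U$ are $\rr$ for $-\delta\le z\le3/2$, and $\rs$ and $\rc$ from $z=1$ and $z=5/4$ up to about $z=10$. The images of these under $g^2$, and the image of the first under $g$, lie below $z=-2$. For $z>-\delta$, both $g\rs$ and $g\rc$ lie in $x<0$, while the slit $\rs$ lies in $x\ge0$. So the contacts listed above are the only ones.

Besides $\rs$, the sheet $S$ contains a short piece of $\rc$ near $z=5/4$ and a piece of $g^{-1}\rr$ with $5\le z\le7$. Each runs from its window to $\rs$. Besides $\rc$, the sheet $C$ contains three disjoint pieces running from $\rc$ to $d$. The windows of $W_{\rs}$ lie at distinct values of $z$, and so do those of $W_{\rc}$.

It remains to compare different vertices in $W_0$. As the constants tend to $0$, the pieces of $\rs$ and $\rc$ in $W_0$ shrink to the following segments of the plane $y=0$:
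\[ I=\{z=1+x/4,\ -99\le x\le0\},\qquad J=\{x=0,\ 2\le z\le104\}. \]
The windows other than $d$ shrink to the lines over $(0,-1)$, $(-99,-95/4)$, $(0,103)$ and $(0,104)$. We use three facts.
\begin{itemize}
\item The plane $y=0$ meets its $\sigma^2$-image only in the line $p_1p_2$, which $I$ and $J$ avoid. On the $(x,z)$-plane, $\sigma^2$ acts by $(x,z)\mapsto(z-2x-100,\ 2z-3x-100)$.
\item The $\sigma^{\pm1}$-images of $y=0$ project to the lines joining $(0,100)$ to the two points that trisect the projection of the edge $p_1p_2$.
\item The function $z-x$ is constant in the long direction of every window, and $\sigma$ replaces it by $100-(z-x)$.
\end{itemize}
These show that the segments and windows of different vertices are disjoint, except possibly for $I$ and $\sigma^{\pm1}I$ inside $\Delta$. But there $I$ runs in $\Delta_2$, while $\sigma^{\pm1}I$ runs in $\Delta_1$. Finally, the segments and windows at $p_1$ avoid the rerouted parts of $\rr$ at the other three vertices.
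\end{proof}

Let $N_\infty$ be the resulting space.

\subsection{The sphere}

\begin{proposition}\label{prop:sphere}
For small enough constants, the nonsingular part of $N_\infty$ contains a map $\Sigma$ of a $2$-sphere and a loop whose intersection number is $\pm1$.
\end{proposition}

\begin{proof}
Choose a point on the segment joining the midpoints of $p_3p_4$ and $p_1p_2$, very near the first midpoint. Make this choice before choosing $\theta$. Cone the quadrilateral $p_1p_3p_2p_4$ from this point. The function $\phi=z-2x$ is $0$ at $p_1$ and $100$ on $A'$. Remove from the cone the corner $\{\phi<1/2\}$ and the corresponding corners at the other vertices. Call the resulting octagon $O_1$, regard it in $\Delta_1$, and put $O_2=\sigma O_1\subset\Delta_2$.

The octagon $O_1$ is close to $A\cup A'$, so it misses $\sigma^{\pm1}I$. For small $\theta$, the pieces $g\rs$ and $g\rc$ run between $O_1$ and $A\cup A'$, so it misses them too. Near $p_1$, its whole width passes through $d$ and then through $\rc$. It therefore follows the route of $\rr$ backwards into $U$. The same happens at $p_2$. Near $p_3$ and $p_4$ it stays in $W_0$.

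Hence $O=O_1\cup O_2$ is a two-sided sphere with four holes in $N_\infty$. It meets the singular set only in the four common edges of the octagons. Push $O$ off these edges, to the side that contains the exterior of $\Delta$ in sheet $1$.

The boundary curve of $O$ at $p_1$ lies in $\phi=1/2$. It consists of an arc $\alpha_1\subset U$ and an arc $\alpha_2\subset\Delta_2$, both in $x\le0$. Each $\alpha_i$ bounds a triangle $V_i$ together with the slit $\rr$. The triangle $V_1$ contains the cross-sections of $g\rs$ and $g\rc$. The triangle $V_2$ misses $\rs$, since $\phi\ge1$ on $I$.

In the cover $\bR^3-\{q\}$ of $U$, consider the box
\[ Q=\{|x|\le1/8,\ |y|\le2,\ z\ge-8,\ \phi\le1/2\}, \]
and let $Q_0$ be its top face. The side $x<0$ of $\rr$ in sheet $2$ is glued to the side $x>0$ in $U$. So $(Q_0-V_1)\cup V_2$ is an annulus with nonsingular interior. It lies on the side to which we pushed $O$, and it joins the boundary curve to $\partial Q_0$.

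The disk $\partial Q-Q_0^o$ misses all lifts of the slits of $U$. Indeed, $\rr$ and all images of slits under positive powers of $g$ lie inside $Q$ or leave through $Q_0$. All other lifts lie in $z\ge1$, above $Q$. We cap the boundary curve with the annulus and this disk. Doing so at all four vertices defines $\Sigma$.

The open ray going down from $q$ along the eigenline of eigenvalue $1/2$ projects to a loop in $U$. It is the core of the half-Hopf manifold $\{z\le-7\}/\langle g\rangle$, which no slit meets. The ray crosses the bottom of $Q$ once, transversally, and the rest of $\Sigma$ does not meet this loop.
\end{proof}

\section{Closing up and the proofs of the main results}\label{sec:close}

We first replace each world by a branched double cover of a large torus. The windows will close up into annuli, and these must have the same period in both of their worlds.

\subsection{Lattices}

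\begin{lemma}\label{lem:lattice}
After a small perturbation of the windows $e_j$ and of the branch lines, there is a rational lattice $\Lambda_W$ for each world $W$ such that the following hold.
\begin{enumerate}
\item Each window has the same primitive period vector in its two worlds.
\item The branch lines of a world have rational directions and are pairwise skew.
\item If a branch line meets a window, their primitive vectors form part of a basis.
\end{enumerate}
The conclusions of Lemma \ref{lem:routes} and Proposition \ref{prop:sphere} persist. The only parallel windows in a world are the windows $d,d'$ of $p_1,p_2$, and likewise those of $p_3,p_4$.
\end{lemma}

\begin{proof}
Work at one vertex at a time. Rotate its windows $e_j$ about vertical axes through small distinct angles. They stay disjoint from the windows to which they were parallel, since those lie at different values of $z$. Disjointness of nonparallel strips or lines is stable under perturbation. So we may then move the $e_j$ to generic rational directions.

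Let the edge vectors of $\Delta$ generate $\Lambda_{W_0}$. The period $p_4-p_3$ of $d$ and $d'$ forms part of a basis with each of the four branch directions. Every window in $W_0$ now has a primitive period. Transport these periods to the other worlds, using $g^{-1}$ where there is an asterisk.

Let the periods of $e_1,e_2,d'$ be a basis of $\Lambda_{W_{\rs}}$. This determines a primitive period for $e_3$. Let the periods of $e_3,e_4,d$ be a basis of $\Lambda_{W_{\rc}}$. This gives (1).

In either of these two worlds, the branch lines meet only the first two windows of the basis. Vectors $(i,j,p)$, with $p$ a prime not dividing $ij$, have dense directions. Each of them forms part of a basis with $(1,0,0)$, and also with $(0,1,0)$. Perturb the branch lines to such directions. Then translate all branch lines slightly to make them skew.

The slits follow these perturbations, acquiring a half twist at each apex. All the passages were transverse, so their pattern is unchanged. The sphere and the loop are compact and avoid the singular set, so they persist.
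\end{proof}

\subsection{A closed branched manifold}
Fix a large ball $B$, centered at the origin, that contains in each world all the rerouted pieces and the sphere. Put $T_W=\bR^3/R\Lambda_W$, with $R$ large. The branch lines and windows close up in $T_W$, and no new intersections appear. For two nonparallel objects that were disjoint, this is because a rational linear form that kills both directions separates them. For parallel ones it is clear, and for those that met it follows from Lemma \ref{lem:lattice}(3).

Rescale by $1/R$. As $R\to\infty$, the ball, the branch lines and the windows shrink to a fixed finite union of closed geodesics through the origin of $\bR^3/\Lambda_W$. The generic choices below are made in these fixed tori, before $R$ is chosen. Genericity guarantees the hypothesis of Lemma \ref{lem:gp} at each step.

For each branch line, add a generic parallel closed geodesic as a new branch line. The total class is then even, so there is a double cover of $T_W$ branched along all these lines. Over $B$ it agrees with $W$.

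Outside $B$, a window may return to its own sheet or to the other one. To control this, use Lemma \ref{lem:gp} to find a thin closed strip, away from the origin, that crosses the limiting geodesic of the window once and misses the other geodesics. Take its two edges generic. If the window returns to the wrong sheet, add these edges to the branch locus and exchange the sheets across the strip.

Four parallel windows in $W_0$ have the same limiting geodesic, but they all behave alike. Indeed, they leave $B$ together in sheet $1$, and by the choice of $\Lambda_{W_0}$ no branch line passes between them outside $B$.

Now every window is a closed annulus in its two worlds, with the same period in both. Perform the surgeries of Section \ref{sec:sphere} in these compact worlds and the four Hopf manifolds. We obtain a closed orientable branched affine manifold $N$, which contains the sphere and the loop of Proposition \ref{prop:sphere}. Its singular circles are the branch lines of the worlds and the edges of the windows.

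\subsection{Removing the singular circles}
To each singular circle $\ell$ we associate a flat torus $T_\ell$. For a branch line of $W$, let $T_\ell=T_W$. For an edge of a window joining $W$ and $W'$, identify the two charts along the window and put $T_\ell=\bR^3/R(\Lambda_W+\Lambda_{W'})$. This is a torus because the lattices are rational, and both worlds map onto it.

In either case, a tube around $\ell$ in $N$ is a finite cover of a tube around a closed geodesic $\bar\ell\subset T_\ell$, branched only along the core.

Treat the circles in turn. In the rescaled $T_\ell$, let $\mathcal K$ be the image of all the geodesics introduced so far in the world or worlds concerned. Lemma \ref{lem:gp} gives a basis $(u,v,w)$, with $u$ along $\ell$, and two disjoint \emph{tripods}. Each tripod is the union of three closed geodesics through one point, in the directions $u,v,w$. Each meets $\mathcal K$ once, away from the origin and on the limit of $\bar\ell$. The first does so with its $v$-geodesic and the second with its $w$-geodesic. The preimages of the tripods in the tori of these worlds are added to the list of geodesics.

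If $\ell$ is a window edge, we impose one more condition. The planes through $\ell$ in the directions $v$ and $w$ must miss the rest of the window and all parallel windows. This holds for an open cone of directions. For $d$ and $d'$, nearly horizontal planes that are not horizontal will do. For the $e_j$, there are no parallel windows.

Now fix $R$ large. Translate each tripod by a bounded amount so that it meets $\bar\ell$ itself. It then misses the images of $B$, of the other singular circles, of the other windows, and of the other tripods.

Use the basis $(u,v,w)$ for the first tripod, and $(u,w,v)$ for the second, to identify $T_\ell$ with $\bR^3/P\bZ^3$. For large $P$, the set $H$ of Proposition \ref{prop:device} is an arbitrarily thin neighborhood of the tripod. After a further small translation, $\bar\ell$ is the circle in part (3) of that proposition.

The part of $N$ lying over $H$ is a finite cover of $H$, branched only over the arc $\bar\ell\cap H$. For a window edge, this holds because the cross-gluing along that window commutes with the maps to $T_\ell$. In this part of $N$, delete the preimage of $L$ and pull back the structure given by Proposition \ref{prop:device}. Do this for all tripods. Then delete the singular circles of $N$, and call the resulting affine manifold $X$.

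\begin{lemma}\label{lem:ends}
Every end of $X$ is a saddle end.
\end{lemma}

\begin{proof}
The ends coming from the links $L$ are finite covers of saddle ends. For a singular circle $\ell$, the geodesic $\bar\ell$ passes through its two sets $H$ and no others. Both passages expand the direction $u$. The first contracts $w$ and fixes $v$, and the second contracts $v$ and fixes $w$. So the holonomy of $\bar\ell$ is diagonal, expanding along $\bar\ell$ and contracting across it. The end of $X$ at $\ell$ finitely covers the resulting saddle end.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The last modifications took place away from the sphere and the loop of Proposition \ref{prop:sphere}, so both lie in $X$. Replace $X$ by the component containing them. By Lemmas \ref{lem:ends} and \ref{lem:double}, its double $M$ is a closed connected orientable affine manifold.

The two halves of $M$ contain two spheres and two loops whose intersection matrix is $\mathrm{diag}(\pm1,\pm1)$. Hence the image of $\pi_2(M)$ in $H_2(M;\bZ)$ has rank at least $2$.

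Consider the prime decomposition of $M$. An irreducible orientable summand has $\pi_2=0$ by the sphere theorem \cite{Hempel}. Collapsing $M$ onto that summand shows that spherical classes have zero component in its homology. So the rank above is at most the number of summands $\SI^2\times\SI^1$, and there are at least two.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:many}]
Take the $k$-fold cyclic cover of $M$ dual to the sphere of one summand $\SI^2\times\SI^1$. It is affine, and it contains $k$ copies of the other summand.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:toral}]
By \cite[Corollary 1.4]{Choi}, a closed affine $3$-manifold with no projectively embedded toral $\pi$-submanifold is irreducible or Hopf, and so is prime. The manifold $M$ is not prime.
\end{proof}

\appendix
\section{Closed geodesics in general position}

\begin{lemma}\label{lem:gp}
Let $\mathcal K$ be a finite union of closed geodesics in $\bR^3/\Lambda$, and let $\ell$ be one of them, with primitive direction $u$. Suppose that every other geodesic of $\mathcal K$ parallel to $\ell$ differs from $\ell$ by an element of infinite order of the quotient $2$-torus. Then there is a basis $(u,v,w)$ of $\Lambda$, with $v,w$ in any given open cone modulo $u$, that has the following property.

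Let $E_v$ be the $2$-torus through $\ell$ spanned by $u$ and $v$. For almost every point of $E_v$, the three closed geodesics through it in the directions $u,v,w$ meet $\mathcal K$ in exactly one point. This point is the intersection of $\ell$ with the $v$-geodesic, and it lies on no other geodesic of $\mathcal K$. The same holds with $v$ and $w$ exchanged, and the two triples can be taken disjoint.
\end{lemma}

\begin{proof}
A geodesic of $\mathcal K$ that is not parallel to $\ell$ lies in $E_v$ for at most one direction $v$ modulo $u$. The same holds for a parallel one other than $\ell$, since an element of infinite order of a $2$-torus lies in at most one circle subgroup. Every open cone in $\Lambda/\bZ u$ contains a basis avoiding these finitely many directions. Let $v,w$ lift such a basis.

Then $E_v\cap\mathcal K$ is the union of $\ell$ and a finite set. The $u$- and $v$-geodesics lie in $E_v$ and almost always miss this finite set. The $v$-geodesic crosses $\ell$ once. The $w$-geodesic meets $\mathcal K$ only for a null set of points of $E_v$.

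No geodesic of the first triple lies in $E_w$. So we may add the first triple to $\mathcal K$ and repeat the argument in $E_w$.
\end{proof}

\end{document}
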